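\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\def\dist{{\rm dist}}
\def\reals{\mathbb R}

\begin{document}

\title[Angle bounds for hexahedral meshes]{Hexahedral meshes of polynomial size with uniform angle bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that any polyhedron with $n$ edges can be meshed by $O(n^8\log n)$ hexahedra whose angles are bounded away from $0$ and $180$ degrees by an absolute constant, apart from elements that collapse onto small angles of the polyhedron itself. Some polyhedra require on the order of $n^3$ elements.
\end{abstract}

\maketitle

\section{Introduction}

Bishop \cite{B1} showed that a simple $n$-gon has a mesh by $O(n)$ quadrilaterals whose new angles lie in $[60^\circ,120^\circ]$. Neither bound depends on the shape of the polygon. We prove a three dimensional counterpart:

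\begin{thm}\label{main}
For each $\theta>0$ there are $c>0$ and $C<\infty$ so that any polyhedron $P\subset\reals^3$ with $n$ edges has a mesh by at most $Cn^8\log n$ hexahedra, each with scaled Jacobian at least $c$. No element is collapsed, except possibly those that meet a $\theta$-sharp edge or vertex of $P$.
\end{thm}

A polyhedron is a compact $3$-manifold bounded by finitely many planar polygons; handles and cavities are allowed. Meshes are face-to-face. A hexahedron is the image of the unit cube under a trilinear map $\Phi$, and its scaled Jacobian is the infimum over the open cube of
$$\frac{\det(\partial_1\Phi,\partial_2\Phi,\partial_3\Phi)}{|\partial_1\Phi|\,|\partial_2\Phi|\,|\partial_3\Phi|}.$$
If this is at least $c$, then the face angles and dihedral angles lie in $[\arcsin c,\pi-\arcsin c]$. A hexahedron is collapsed if some of its edges have length zero, as in a wedge or a cone.

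A point $v\in\partial P$ is $\theta$-sharp if there are edges or faces $Z,Z'$ containing $v$, and points $x\in Z$ arbitrarily close to $v$, with $\dist(x,Z')<\theta\,\dist(x,Z\cap Z')$. Roughly, $Z$ and $Z'$ meet at an angle less than $\theta$. Fixing $\theta$ makes $c$ and $C$ absolute constants.

Without angle bounds, $O(n^2)$ tetrahedra suffice for any polyhedron \cite{Ch}, and each can be cut into four hexahedra. Angle bounds force more elements:

\begin{thm}\label{lower}
For each $c>0$ and $k\geq2$ there is a polyhedron with $24k+12$ edges, homeomorphic to a ball and without $\frac12$-sharp points, whose meshes by uncollapsed hexahedra of scaled Jacobian $\geq c$ all have at least $k^3$ elements.
\end{thm}

In the plane, Bishop's theorem sharpened a result of Bern and Eppstein \cite{BE}, and it was extended to planar straight line graphs in \cite{B3}. In space, the meshes of Mitchell and Vavasis \cite{MV} have good angles, but their size depends on the geometry and can be exponential in the length of the input. For tetrahedra with two-sided angle bounds this cannot be avoided \cite{BCER}. The hexahedral meshes of Eppstein \cite{Ep} and Erickson \cite{Er} are small, but they are topological and come with no angle bounds. See \cite{Pi} for a survey. To our knowledge, no polynomial bound was known for hexahedral meshes with bounded angles.

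Theorem \ref{main} asserts existence only. We have not computed $c$, the faces of our elements need not be planar, and the true exponent remains open between $3$ and $8$.

Conformal maps are not available here, but we keep the idea from \cite{B1,B2} of filling thin parts with a few long elements. We divide space into polynomially many ``rooms'', in each of which the nearby edges of $P$ are almost parallel or almost concurrent. A two dimensional mesh is carried through each room along these edges. The meshes of different rooms do not match, and we join them by fat tetrahedra in thin layers along the walls. Finally we cut along the faces of $P$.

Several tools are borrowed: Thurston's jiggling \cite{Th}, the merging of fat triangulations in \cite{CMS}, and the separate treatment of local components of $P$ in \cite{MV}. Layers bounded by Lipschitz graphs also occur in space-time meshing \cite{US}. The last step uses a published hexahedral mesh of a pyramid \cite{VPR}.

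\section{Fat cells and good prisms}

We use a small parameter $\eta=2\pi/m$, with $m$ an integer depending only on $\theta$, and we put $\epsilon=\eta^3$. Constants implicit in $O(\cdot)$, $\lesssim$ and $\simeq$ are absolute, and $\eta$ is chosen after them. We write $O_\eta$ when the constant may depend on $\eta$ and $\theta$.

A convex polytope with $O(1)$ vertices is \emph{fat} if each face of positive dimension contains a ball, of its own dimension, with radius comparable to the diameter of the polytope. A \emph{nearly fat} cell is obtained by moving the vertices by $O(\eta)$ times the diameter; its quadrilateral faces may be bilinear. Coning the faces from their centers, in order of dimension, divides a fat polytope into fat simplices. Doing this to Whitney cubes gives fat triangulations whose local size is comparable to any given positive $1$-Lipschitz function.

A \emph{prism} is the image of $Y\times[0,1]$, where $Y$ is a triangle or a square, under a map that is affine in the last variable $t$ and affine or bilinear on $Y$. It has two \emph{ends}, and the edges that join them are its \emph{rails}. It is \emph{good} if the following hold for every rail $g$. The edges of the ends make angle $\gtrsim1$ with $g$. The projections of the ends along $g$ are positively oriented convex polygons with angles bounded away from $0$ and $\pi$. Corresponding sides of these polygons have the same direction up to $O(\eta)$. A collapsed good prism is a limit of good prisms.

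\begin{lemma}\label{prism}
A good prism over a square has scaled Jacobian $\gtrsim1$. In a good prism over a triangle, each slice $t={\rm const}$ is a fat triangle making angle $\gtrsim1$ with $\partial_t\Phi$.
\end{lemma}

\begin{proof}
In the first case each $\partial_i\Phi$ is a convex combination of the four edges in one family. Any three edges $g_1,g_2,g_3$ from different families satisfy $\det(g_1,g_2,g_3)\gtrsim|g_1||g_2||g_3|$. Now expand the determinant. In the second case the ends project along each rail to fat triangles that are homothetic up to $O(\eta)$. The same is then true of the slices, and $\partial_t\Phi$ is a convex combination of the rails.
\end{proof}

We will use the standard degree argument: if the cells of a manifold complex are mapped with positive Jacobians, and its boundary is mapped to the boundary of a region (as a chain), then the cells mesh that region.

\begin{lemma}\label{jiggle}
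Move the vertices of a finite fat triangulation independently and uniformly, in balls whose radii are a small fixed multiple of the local size. Suppose each simplex has a bad event, depending only on its vertices, whose probability is below a small absolute constant. Then some choice avoids all the bad events.
\end{lemma}

\begin{proof}
Each simplex meets $O(1)$ others, so the Lov\'asz local lemma \cite{EL} applies.
\end{proof}

In units of the local size, a perturbed edge comes within $s$ of a given line with probability $O(s)$. This is because the joint density of its endpoints is bounded, and the bad translations of a segment have measure $O(s)$. The same estimate holds for the distance between a point and a triangle, and for the angle between a triangle and a given direction.

\begin{lemma}\label{complete}
Let $K_1$ be a finite embedded complex in a ball $X$, and let $K_0$ be a subcomplex lying in the interior of $|K_1|$. Let $h$ be $1$-Lipschitz, and positive off the interior of $|K_0|$. Suppose the $3$-cells of $K_1$ outside $K_0$ are fat tetrahedra of diameter $\simeq h$. Then $K_0$ extends to a mesh covering $X$ by adding $O(1+\int_{X\setminus|K_0|}h^{-3})$ fat tetrahedra of diameter $\simeq h$.
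\end{lemma}

\begin{proof}
Barycentrically subdivide the simplices not in $K_0$ a few times, so that at least four layers of cells separate $K_0$ from $\partial|K_1|$. Let $N_1$ be the union of the cells that meet $K_0$, and $N_2$ the union of those that meet $N_1$.

Take a fat triangulation $K_2$ covering $X\setminus|K_0|$, whose size is so small a multiple of $h$ that its cells meeting $N_1$ lie in $N_2$ and those meeting $N_2$ lie in $|K_1|$. By Lemma \ref{jiggle} we may assume that a simplex of $K_2$ and a simplex of $K_1$ outside $K_0$ are $\gtrsim h$ apart whenever their dimensions sum to at most $2$. By compactness, every nonempty intersection of two of their tetrahedra is then fat.

Let $N_3$ be the union of the tetrahedra of $K_2$ that miss $N_1$. Cut each tetrahedron of $N_2$ that meets $N_3$ by the cells of $K_2$. Cut each tetrahedron of $N_3$ that meets $N_2$ by the cells of $K_1$. The two subdivisions agree on the overlap, and no cell touching $K_0$ has been cut. Finally cone all faces outside $K_0$ from their centers, in order of dimension. This restores conformity and gives fat tetrahedra.
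\end{proof}

\section{A subdivision of space into rooms}

A \emph{flat} is the line of an edge of $P$ or the plane of a face. For a flat $X$, let $u_X(p)$ be the vector from $p$ to the nearest point of $X$. Along the line $\ell$ of an edge, $u_X$ is an affine function of arclength, with derivative $\beta_{\ell,X}$. Let $V$ consist of the vertices of $P$ and, whenever $\beta_{\ell,X}\neq0$, the point of $\ell$ where $|u_X|$ is least. It has $O(n^2)$ points. Let $E$ be the union of the edges of $P$, and set
$$a(x)=\dist(x,V),\qquad d(x)=\dist(x,E),\qquad h(x)=\eta\min(d(x),\epsilon a(x)).$$
The function $h$ will be the width of our elements. By the choice of $V$,
\begin{equation}\label{slow}
|\beta_{\ell,X}|\leq |u_X(p)|/a(p),\qquad p\in\ell\setminus V.
\end{equation}

Choose $\delta$ so that the balls $B(v,10\delta)$, $v\in V$, are disjoint and meet only edges and faces that contain $v$. Let $\deg v$ be the number of edges containing $v$, or $1$ if there are none. Put
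$$\rho(x)=\min\Big(\frac1{\deg v},\frac{\delta}{n|x-v|}\Big)\ \text{ on }B(v,\delta),\qquad \rho(x)=\frac1n\ \text{ elsewhere},$$
and let $\omega=\epsilon\rho a$. Then $\rho\geq1/n$, at most $1/\rho(x)$ edges meet $B(x,a(x))$, and $|\nabla\log\omega|\leq2/a$.

Choose $\Lambda$ with $P\cup V\subset B(0,\Lambda)$. The \emph{critical radii} of $v\in V$ are the positive numbers in the following list:
\begin{enumerate}
\item $\delta$, $\delta/n$ and $\Lambda$;
\item the distances from $v$ to the flats and to the points of $V$;
\item the ratios $|u_X(p_0)|/|\beta_{\ell,Y}|$, where $X,Y$ are flats, $\ell$ is the line of an edge, and $p_0$ is the point of $\ell$ nearest to $v$.
\end{enumerate}
There are $O(n^3)$ of them. Let $b=(n/\epsilon)^{10}$. A radius $s<\Lambda$ is \emph{free} if no critical radius lies in $[s/b,bs]$.

Fix orderings of $V$ and of the edges. Suppose $(r,R)$ is a maximal interval of free radii, $R\geq2r$, and $v$ is the first point of $V\cap B(v,R)$. Then we call $\{r\leq|x-v|\leq R\}$ a \emph{shell}. Each $v$ is the center of a shell with $r=0$. Any flat that comes near a shell passes within $r/b$ of its center, and $\rho$ is constant on each shell. Let $G$ be the part of $B(0,3\Lambda)$ outside the shells.

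\begin{lemma}\label{shells}
There are $O(n^5)$ shells, and they remain disjoint if $r$ is halved and $R$ is doubled. Moreover $\int_Ga^{-3}=O_\eta(n^5\log n)$.
\end{lemma}

\begin{proof}
Suppose two enlarged shells share a point, at distances $s\geq s'$ from their centers $v,v'$. Then $|v-v'|\leq2s$, so $|v-v'|\leq r/b$. Hence $s'\simeq s$, and the shells surround the same subset of $V$. Thus $v=v'$ and the shells coincide.

For $x\in G$, let $v$ be the first point of $V\cap B(x,3a(x))$. Then $|x-v|$ is within a factor $10b$ of a critical radius of $v$, since otherwise $x$ would lie in a shell about $v$. Each of the $O(n^5)$ critical radii therefore contributes $O(\log b)$ to the integral.
\end{proof}

Cover $G$ by a fat triangulation with diameters $\simeq\epsilon a$ and at most $\epsilon a$. A tetrahedron $\sigma$ is \emph{active} if an edge of $P$ passes within $5\epsilon a$ of it. Its \emph{strands} are the edges that pass within $100\epsilon a$. By (\ref{slow}) they all make angle $O(\epsilon)$ with one direction $e=e_\sigma$. If $\sigma$ meets the boundary of a shell, then $e$ is radial up to $O(\epsilon)$.

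There are at most $1/\rho$ strands, so by Lemma \ref{jiggle} we may assume the following for each active $\sigma$.
\begin{enumerate}
\item The faces of $\sigma$ make angle $\gtrsim1$ with $e$.
\item The strands are at distance $\gtrsim\omega$ from the edges of $\sigma$.
\item The points where strands cross the boundaries of shells are at distance $\gtrsim\omega$ from the faces of $\sigma$.
\end{enumerate}

The \emph{rooms} are the shells and the sets $\sigma\cap G$. There are $O_\eta(n^5\log n)$ of them. All shells count as active, and their strands are the segments in which the edges of $P$ cross them.

By (1), an active room $\sigma\cap G$ is the region between two $O(1)$-Lipschitz graphs in the direction $e$. By (2) and (3), a strand either misses a room by $\gtrsim\omega$ or crosses it in a segment of length $\gtrsim\omega$. Within distance $\simeq\omega$ of an end of that segment, the boundary of the room is a single plane or sphere, shared with one other active room. We call this surface the \emph{wall}. The only exception is an end at the center of a shell with $r=0$.

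\section{Distances along a strand}

Each active room has two reference surfaces $S$ and $S'$. For $\sigma\cap G$ they are the planes perpendicular to $e$ at distance $2\epsilon a$ before and after a point of $\sigma$. For a shell they are the outer and inner spheres. Parametrize each strand affinely by $p(t)$, $0\leq t\leq1$, from $S$ to $S'$.

A \emph{type} is one of the functions
$$\lambda(t)=1\quad\text{(parallel)},\qquad \lambda(t)=1-t+tr/R\quad\text{(conical)}.$$
The conical type is used only in shells.

\begin{lemma}\label{types}
Fix a strand. Consider the functions $|u_X(p(t))|$ for flats $X$, the function $\omega(p(t))$, and the functions $\min(\dist(p(t),Z),\omega(p(t)))$ for edges and faces $Z$. Each such function $g\not\equiv0$ has a type $\lambda$ so that $g(t)=\lambda(t)g(0)(1+O(\epsilon))$. For flats we also have
$$u_X(p(t))=\lambda(t)\big(u_X(p(0))+O(\epsilon)|u_X(p(0))|\big).$$
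If two of the functions have different types, then one is at most $(\epsilon/n)^8$ times the other for all $t$.
\end{lemma}

\begin{proof}
If $\dist(p,Z)<a(p)$, then the nearest point of $Z$ is not a vertex, so $\dist(p,Z)=|u_X(p)|$ for some flat $X$. Thus a function of the third kind is Lipschitz, and at each $t$ it equals one of the first two kinds. In a room $\sigma\cap G$ the strand has length $O(\epsilon a)$. The lemma then follows from (\ref{slow}) and the bound on $\nabla\log\omega$.

In a shell, write $u_X=u_X(p_0)+s\beta_{\ell,X}$, where $s$ is arclength from $p_0$. Up to a relative error $O(1/b)$, $s$ runs from $R$ to $r$. The ratio $|u_X(p_0)|/|\beta_{\ell,X}|$ is at most $r/b$ or at least $bR$. In the first case $X$ is conical and in the second it is parallel, with error $O(1/b)$. If $X$ is parallel and $Y$ is conical, then $|u_X|/|u_Y|$ is comparable to $|u_X(p_0)|/(s|\beta_{\ell,Y}|)$. So it is $\lesssim1/b$ throughout or $\gtrsim b$ throughout.

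The function $\omega$ is conical, with error $O(1/b)$, and it lies between constant multiples of $\epsilon s/n$ and $\epsilon s$. For a parallel flat, $|u_X|\simeq|u_X(p_0)|=\dist(v,X)+O(r/b)$, which is $\lesssim r/b$ or $\gtrsim bR$. This proves the separation for the first two kinds of function.

By continuity, a function $g$ of the third kind can agree only with functions of a single type. There are $O(n)$ of these, so $g/\lambda$ varies by a factor $1+O(n/b)$.
\end{proof}

\section{Meshing the cross-sections}

Fix an active room. We mesh $S$; for a room $\sigma\cap G$ only the part within $10\epsilon a$ of $\sigma$ will be used. For a point $p$ on a strand, let $\mathcal D(p)$ consist of $\omega(p)$ and the numbers $\min(\dist(p,Z),\omega(p))$, where $Z$ ranges over the edges and faces. This set has $O(n)$ elements, and one of them is $0$.

Suppose a strand meets $S$ at $p$ and $g_-<g_+$ are consecutive elements of $\mathcal D(p)$. Put $s_-=g_-/\epsilon$ and $s_+=\epsilon g_+$. Suppose that $s_+\geq(1+\eta)s_-$, and that our strand is the first edge within distance $g_-$ of $p$. Then we place a \emph{ring} around it, as follows.

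For each edge of $P$ fix, once and for all, a regular $m$-gon inscribed in the unit circle of its normal plane. Dilate this polygon by $s_-$ and $s_+$, center both copies at $p$, and project their vertices to $S$ parallel to the strand. The ring consists of the $m$ quadrilaterals between the two copies. Their $m$ edges joining the copies are called \emph{radial}. We add ten more layers of quadrilaterals on each side, using the radii $s_+(1+\eta)^j$ and $s_-(1+\eta)^{-j}$, and call these the \emph{zones} of the ring. Every strand has a ring with $s_-=0$; it is collapsed and has no inner zone. At distance $s$ from $p$ in a ring or zone,
\begin{equation}\label{hring}
h=\eta s(1+O(\epsilon)).
\end{equation}

\begin{lemma}\label{rings}
Different rings, with their zones, are disjoint. Suppose $y\in S$ is in no ring, and its nearest strand meets $S$ at $p$, with $|y-p|\leq50\epsilon a$. Then $\min(|y-p|,\omega(p))$ is within a factor $O(1/\epsilon)$ of an element of $\mathcal D(p)$.
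\end{lemma}

\begin{proof}
Suppose a point lies in two rings or their zones, at distances $s\geq s'$ from the centers $p,p'$. Then $|p-p'|\leq2s\ll g_+$, so the second strand is within $g_-=O(\epsilon s)$ of $p$. Hence $s'\simeq s$, and the first strand is likewise within $g'_-$ of $p'$. Each strand precedes the other, so the rings are the same.

If the second claim fails, then $g_-/\epsilon\ll|y-p|\ll\epsilon g_+$ for two consecutive elements of $\mathcal D(p)$. Let the first edge within $g_-$ of $p$ meet $S$ at $p'$. The elements of $\mathcal D(p')$ differ from those of $\mathcal D(p)$ by $O(g_-)$. So $\mathcal D(p')$ has a corresponding gap, with the same edges below it, and the ring of that gap contains $y$.
\end{proof}

Start with the vertices of the zones. As long as possible, add points $y\in S$, outside the rings and zones, that are at least $h(y)$ from all earlier points. Take the Delaunay triangulation, in the plane or on the sphere. The zones are almost square grids, so the edges of the first five layers on each side of a ring have empty diametral disks and are Delaunay edges. In these layers, and in the ring, we keep the quadrilaterals. The remaining triangles have sides $\gtrsim h$ and circumradius $O(h)$, so they are fat. Call the resulting mesh $T$.

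By Lemma \ref{rings}, outside the rings each strand accounts for $O_\eta(1)$ dyadic scales per element of $\mathcal D(p)$, and for $O(\log n)$ scales between $\omega$ and $50\epsilon a$. Each scale contributes $O_\eta(1)$ cells. Thus $T$ has $O_\eta(n^2)$ cells.

Next we move $T$ through the room. The \emph{owner} of a vertex $y$ in a zone is the strand of that zone. Otherwise it is the nearest strand, if this is within $50\epsilon a$. The type $\lambda$ of $y$ is the type of an element of $\mathcal D(p(0))$ within a factor $O(1/\epsilon)$ of $\min(|y-p(0)|,\omega)$. This is well defined by Lemmas \ref{types} and \ref{rings}. The \emph{trajectory} of $y$ is the straight line
$$y(t)=p(t)+\lambda(t)(y-p(0)).$$
A vertex with no owner is needed only in a shell. It is conical, and $y(t)=v+\lambda(t)(y-v)$. Every trajectory is within $O(\epsilon)$ of the direction $e$, or of the radial direction in a shell.

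\begin{lemma}\label{motion}
Let $y$ be a vertex of type $\lambda$, not on a strand.
\begin{enumerate}
\item $h(y(t))=\lambda(t)h(y)(1+O(\epsilon))$.
\item If $yy'$ is an edge of $T$, other than a radial edge of a ring, then $y(t)-y'(t)=\lambda(t)(y-y'+O(\eta)h(y))$.
\item Let $f$ be the signed distance to the plane of a face of $P$. If $|f(y(t))|\lesssim h(y(t))$ for one $t$, then $f(y(t))/h(y(t))$ is independent of $t$ up to $O(\eta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $y$ has an owner. Let $s=|y-p(0)|$, so that $h(y)\simeq\eta s$. Let $g$ be the function that defines the type of $y$. Then $\epsilon s/n\lesssim g(0)\lesssim s/\epsilon$. We claim that if $|u_X(p(t))|\lesssim\lambda(t)s$ for one $t$, then for all $t$
\begin{equation}\label{still}
u_X(p(t))=\lambda(t)\big(u_X(p(0))+O(\epsilon s)\big).
\end{equation}
If $X$ has type $\lambda$, this is Lemma \ref{types}. Otherwise the separation in that lemma gives $|u_X|\leq(\epsilon/n)^8g\lesssim\epsilon\lambda s$ throughout, and (\ref{still}) holds again.

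Since $u_X$ is affine, (\ref{still}) also holds with $y(t)$ in place of $p(t)$. This gives (3), because $\epsilon s\simeq\eta^2h(y)$. It also shows that $d(y(t))=\lambda(t)d(y)(1+O(\epsilon))$. The function $a(y(t))$ satisfies the same estimate unless $y$ is a parallel vertex in a shell. In that case $g\leq(\epsilon/n)^8\omega$, so $d\ll\epsilon a$ throughout. This proves (1).

For (2), let $p'(t)$ be the owner of $y'$ and let $X$ be its line. The affine functions $p'(t)-p(t)$ and $u_X(p(t))$ agree up to a relative error $O(\epsilon)$ at $t=0$ and $t=1$. So (\ref{still}) holds for $p'(t)-p(t)$, and we only need $y$ and $y'$ to have the same type. If $|p'(0)-p(0)|\geq\epsilon^2s$, then both have the type of the distance between the two strands. If not, this distance stays $O(\epsilon^2\lambda s)$, and then the function $g$ has a counterpart of the same size and type along $p'(t)$. (If $s\geq\omega$, both types are simply that of $\omega$.)

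For a vertex without an owner, all three claims hold because the flats near a shell pass within $r/b$ of its center.
\end{proof}

By (2), the points $y(t)$ span an embedded mesh $T_t$ for each $t$ with $\lambda(t)>0$. Away from the rings it is locally a homothetic copy of $T$, up to $O(\eta)$. A ring is carried to a ring with radii $g_-(t)/\epsilon$ and $\epsilon g_+(t)$, up to a factor $1+O(\epsilon)$. If $g_-$ and $g_+$ have the same type, the ratio of these radii hardly changes. If they do not, it stays very large.

\section{Meshing the rooms}

A trajectory that meets its room does so in a segment. Fix a large absolute constant $M$. Keep those cells of $T$ for which this segment has length at least $10Mh$ at every vertex. A ring has radius at most $\epsilon\omega$. So if its strand crosses the room, then the ring, its zones and all the cells inside it are kept. If not, none of them is.

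On the trajectory of each vertex of a kept cell, choose the points at distance $Mh$ and $2Mh$ from each end of the segment, with $h$ evaluated at that end. We call these \emph{level 1} and \emph{level 2}. Over each kept cell we get three prisms: two \emph{pads} between levels 1 and 2, and a \emph{middle} cell between the two copies of level 2. The room is bounded by Lipschitz graphs and $M$ is large, so these prisms lie inside it, at distance $\gtrsim h$ from its boundary. At the scale $h$ they are $O(\eta)$ perturbations of exact prisms over $T_t$, so they form an embedded complex.

Now consider a wall crossed by the strand of a ring. By Lemma \ref{types}, the ring comes from a gap of $\mathcal D(q)$, where $q$ is the crossing point. If its radii have ratio at least $1+2\eta$ at the wall, then the next room has a ring for the same gap. It has the same strand, and hence the same polygon, and its radii at the wall agree with ours up to a factor $1+O(\epsilon)$. Whenever both rooms have such a ring, we join their level 1 vertices across the wall, over the ring and over two layers of each zone. The resulting hexahedra form a \emph{collar}. Let $K_1$ be the complex of all pads, middle cells and collars.

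We \emph{mark} the rails of the middle cells and the copies of the radial edges of rings. A cell is \emph{long} if it has a marked edge whose length is at least $M'h$ at one of its endpoints, where $M'$ is an absolute constant much larger than $M$. The other cells are nearly fat, with diameter $\simeq h$. Middle cells over rings and zones are always long.

No long cell touches $\partial|K_1|$. Indeed, the neighbors of a long middle cell are kept, and they are all covered by pads. A long pad lies over a ring, so it is covered by a collar and flanked by zones. A long collar cell is also flanked by zones.

We make three changes to $K_1$. First, some long hexahedra have two opposite faces with no marked edges. These are the middle cells over zones, and the pads and collar cells over rings. Split each of them into two triangular prisms. Second, keep the marks only on edges of long cells. Third, split by a diagonal each quadrilateral face that does not belong to a long cell, and cone every cell that is not long from its center. This produces fat tetrahedra, and pyramids whose bases are faces of long cells.

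Let $K_0$ consist of the long cells and the pyramids. It lies in the interior of $|K_1|$, and $E\cup V$ lies in the interior of $|K_0|$. Let $K$ be the extension of $K_0$ given by Lemma \ref{complete}.

A \emph{class} is a connected component of the graph of marked edges, possibly a single vertex. Here we treat collapsed cells combinatorially as if they were not collapsed. A class is then a vertex, an edge, or a quadrilateral made of two rails and two radial edges. For a class $W$ and $A>0$, let $U_W(A)$ be the interior of the convex hull of the closed balls $\overline B(w,Ah(w))$, $w\in W$.

\begin{lemma}\label{ambient}
The mesh $K$ has $O_\eta(n^7\log n)$ cells and the following properties.
\begin{enumerate}
\item Each cell is a fat tetrahedron, a nearly fat pyramid with two opposite base edges marked, or a good prism of the form $\Delta^2\times I$ or $\Delta^1\times I\times I$. In the prisms, which may be collapsed, the edges along the factors $I$ are marked.
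\item Unmarked edges have length $\simeq h$, and marked edges have length $\gtrsim h$ at both endpoints. The rails of a prism have the same direction up to $O(\eta)$. Its copies of $\Delta^j$, divided by $h$ and projected along a rail, agree up to translation and an error $O(\eta)$.
\item $U_W(1/(2\eta))$ misses $E$.
\item Fix an absolute constant $A$. If a face of $P$ meets $U_W(A)$ and $f$ is the signed distance to its plane, then $f/h$ is bounded on $W$ and constant up to $O(\eta)$ (omitting vertices where $h=0$).
\end{enumerate}
\end{lemma}

\begin{proof}
In an inactive room $h=\eta\epsilon a$, so $\int h^{-3}=O_\eta(1)$ there. In an active room, the part of the column over a cell of $T$ that is not covered by long cells has volume $O(h^3)$, and $h$ is nearly constant on it. (For a shell this is applied at each end separately.) So each room contributes $O_\eta(n^2)$ cells, which gives the count.

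For middle cells, (1) and (2) follow from Lemma \ref{motion}, the description of the moving rings, and the Lipschitz bound on the walls. For pads and collars over a ring we take the radial edges as rails. Let $q$ be the point where the strand crosses the wall. By (\ref{hring}), the vectors $(w-q)/h(w)$ at the two ends of a radial edge agree up to $O(\epsilon/\eta)$. So, up to this error, the cell is a frustum of a cone with apex $q$ and opening $O(\eta)$. Its ends are spanned by the direction of the strand and a side of the $m$-gon, and they are uniformly transverse to the rails. This gives (1) and (2).

Claims (3) and (4) are trivial for a single vertex. For a class on one trajectory they follow from Lemma \ref{motion}, since $\lambda$ is affine in $t$.

Suppose the class contains a radial edge. Each of its vertices has the form $p(t)+s(\nu+O(\epsilon))$, where $\nu$ is one fixed vertex of the $m$-gon and $s$ is the inner or outer radius of the ring at time $t$. Then (3) follows from (\ref{hring}). A face that meets $U_W(A)$ lies below the gap defining the ring, so $|f(p(t))|\lesssim g_-(t)\lesssim\epsilon s$. Hence $f/h=\eta^{-1}\nabla f\cdot\nu+O(\epsilon/\eta)$ on all of $W$. This common value is bounded, since $f$ vanishes somewhere in $U_W(A)$.
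\end{proof}

\section{Cutting along the faces}\label{cut}

The mesh $K$ respects the edges of $P$ but not its faces. Many faces may pass through one cell, and we cannot keep the vertices of $K$ away from all of them at once. We therefore move the vertices separately for each local component of $P$.

An \emph{admissible} motion displaces every vertex $w$ of a class $W$ by $h(w)\xi_W$, where $|\xi_W|\leq c_0$ and $c_0$ is a small absolute constant. It preserves (1) and (2) of Lemma \ref{ambient}, and so it gives another mesh. For a cell $\tau$, let $N(\tau)$ be the interior of the convex hull of the closed balls $\overline B(w,2c_0h(w))$ about its vertices. Fix $A$ so large that $N(\tau)\subset U_W=U_W(A)$ whenever $W$ contains a vertex of $\tau$.

By Lemma \ref{ambient}(3), the faces that meet $U_W$ cross the larger convex set $U_W(1/(2\eta))$ completely, and they are disjoint there. By (4) they all pass within $O(h)$ of the vertices of $W$. So they are parallel up to $O(\eta)$, and each component $\Omega$ of $P\cap U_W$ is cut out of $U_W$ by at most two of them. Using (4) again, we can choose a vector $\xi(W,\Omega)$ so that the displaced vertices of $W$ are at distance $\gtrsim h$ from the planes of these faces. We only have to avoid two thin slabs in the ball $|\xi|\leq c_0$.

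Let $\tau$ be a cell and $\Omega$ a component of $P\cap N(\tau)$. Move each class $W$ of $\tau$ by $\xi(W,\Omega_W)$, where $\Omega_W$ is the component of $P\cap U_W$ containing $\Omega$. The part of the moved cell that lies in $\overline\Omega$ is called a \emph{piece}. There are $O(n)$ pieces for each cell.

The pieces tile $P$ face-to-face. To see this, fix $x\in P\setminus(E\cup V)$. For each $W$ with $x\in U_W$, use the component of $P\cap U_W$ that contains $x$, and leave the other classes fixed. This is a single admissible motion of $K$. Near $x$, the pieces are exactly the intersections of $P$ with the cells of this one mesh.

A plane that bounds a piece does not cut any marked edge, and it cuts unmarked edges at angle $\gtrsim1$ and at distance $\gtrsim h$ from their endpoints. We replace each piece by the cell with the same vertices and straight edges.

\begin{lemma}\label{pieces}
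After splitting pentagonal faces into triangles, we obtain a mesh of $P$ by $O_\eta(n^8\log n)$ good prisms and nearly fat polyhedra. All faces are triangles or quadrilaterals. The only collapsed cells are pieces of collapsed cells of $K$.
\end{lemma}

\begin{proof}
Consider a piece of a tetrahedron or pyramid. If it contains a vertex of the cell, it is nearly fat, because its bounding planes are almost parallel and stay $\gtrsim h$ from all the vertices. Otherwise it lies between two planes that cut the same edges. Its ends are then fat triangles or quadrilaterals; a pyramid has no pentagonal section that avoids the marked edges. Corresponding sides of the ends are parallel up to $O(\eta)$, and the rails are transverse to both planes. So the piece is a good prism, however thin it is.

Consider a piece of $\Delta^j\times I^{3-j}$. By Lemma \ref{ambient}(4), each plane cuts corresponding edges of the copies of $\Delta^j$ in the same ratio, up to $O(\eta)$. So the piece is combinatorially $Y\times I^{3-j}$, where $Y$ is a piece of $\Delta^j$. Its new edges along each factor $I$ have the directions of the old ones, up to $O(\eta)$. If $j=1$ it is a good prism. If $j=2$, then $Y$ is a triangle, quadrilateral or pentagon with angles bounded away from $0$ and $\pi$, and corresponding sides of the ends are almost parallel in projection. So the piece is a good prism unless $Y$ is a pentagon.

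Every pentagonal face is a piece of a triangle and contains a vertex of that triangle, so it is planar and fat. Cone each one from the mean of its vertices. This splits a prism over a pentagon into five good prisms.

All Jacobians are positive. Boundary faces remain in the planes of the faces of $P$, and the edges lying in $E$ have not moved. So the boundary of the straightened complex is $\partial P$, and the degree argument shows that it meshes $P$.
\end{proof}

\section{Converting to hexahedra}

We first remove the collapsed cells at points that are not sharp. Near such a point, no piece of a collapsed cell is bounded by two faces of $P$. Both faces would pass within $O(h(w))$ of a vertex $w$, while their intersection is at least $h(w)/\eta$ from $w$. This is impossible if $\eta$ is small compared to $\theta$.

Consider the collapsed rings around an edge that is not sharp. A piece of a pad or collar cell is a cone over a fat planar polygon of size $\simeq h$, with height $\simeq h/\eta$. We regard it as a fat polyhedron, with a constant depending on $\eta$. A piece of a middle cell is a wedge. We regard it as a prism over a triangle, with one rail on the edge. Its slices have one side $\simeq h$ and two sides $\simeq h/\eta$. By Lemma \ref{prism}, applied to the collapsed hexahedron, these slices are fat and transverse to $\partial_t\Phi$, with constants depending on $\eta$.

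Next suppose $v\in V$ is not sharp, and consider its shell with $r=0$. We have $\deg v=O(\theta^{-2})$, and the nonzero elements of $\mathcal D(p)$ are at least $\min(\theta|p-v|,\omega(p))$. So the only rings in this shell are the collapsed ones, and $R/h=O_\eta(1)$ at the vertices of $T$ off the strands. The inner pads have shrunk to $v$ and are discarded. Each piece of a middle cell is a cone from $v$ over a planar convex polygon. We regard it as a fat polyhedron, again with a constant depending on $\eta$ and $\theta$.

Now only sharp edges and vertices carry collapsed cells. To finish we need one published fact. The \emph{midpoint subdivision} cuts a triangle into three quadrilaterals, and a quadrilateral into four, by joining its centroid to the midpoints of its sides.

\begin{lemma}[Verhetsel, Pellerin and Remacle \cite{VPR}]\label{pyramid}
A square pyramid has a mesh by trilinear hexahedra with positive Jacobians that induces the midpoint subdivision on its boundary.
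\end{lemma}

Their mesh has $44$ elements and was found by computer; an earlier solution is given in \cite{YS}. The conclusion is preserved by affine maps and by small perturbations of the vertices.

\begin{proof}[Proof of Theorem \ref{main}]
Fix a large integer $N$. Divide every edge into $N$ equal parts, every face into $N^2$ triangles or quadrilaterals, and every prism correspondingly into $N^3$ prisms. Cone each nearly fat polyhedron from its center over its subdivided boundary. This gives tetrahedra and pyramids. The base of such a pyramid is a small part of a fat bilinear patch. So after an affine map the pyramid is within $O_\eta(1/N)$ of the standard one. Choose $N$, depending only on $\theta$, so that Lemma \ref{pyramid} applies to it.

Mesh these pyramids by that lemma. Using midpoints and centroids, divide each tetrahedron into four hexahedra, each triangular prism into six, and each hexahedron into eight. Every face receives its midpoint subdivision, so the result is a mesh.

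The tetrahedra and pyramids belong to a compact family of shapes, so their hexahedra have scaled Jacobian at least some $c(\theta)>0$. The same holds in the prisms, by Lemma \ref{prism} and the description of the wedges above. A hexahedron is collapsed only if it contains a collapsed edge of the original prism, and so only if it meets a sharp point. The number of elements is $O_\eta(n^8\log n)$.
\end{proof}

\section{The lower bound}

\begin{proof}[Proof of Theorem \ref{lower}]
Start with the box $0\leq x\leq k^2+k+2$, $|y|,|z|\leq4k^2$. Drill $2k$ holes, running from $x=0$ to $x=k^2+k+1$. Their cross-sections are axis-parallel squares of side $s$, centered at
$$(y,z)=(i,0),\quad 1\leq i\leq k,\qquad\text{and}\qquad (y,z)=(x-kj,3s),\quad 1\leq j\leq k.$$
At each of the $k^2$ integers $x=kj+i$, two holes are $2s$ apart. Now multiply $y$ and $z$ by $\gamma$. We will choose $s$ small in terms of $c$ and $k$, and then $\gamma$ much smaller. The result is a ball with $24k+12$ edges, all of whose angles are nearly $90^\circ$ or $270^\circ$.

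Suppose it has a mesh as in the theorem with $N<k^3$ elements. For each integer $l$ with $k<l<k^2+k$, choose an interval $J_l\subset[l+\frac13,l+\frac23]$ of length $\gtrsim1/N$ that contains the $x$-coordinate of no vertex. Let $\mathcal L_l$ be the set of elements that cross $J_l$.

An edge crossing any $J_l$ is almost parallel to the $x$-axis, so two such edges of one element cannot share a vertex. The only cuts of the cube graph that are matchings are its three families of parallel edges. So each element of $\mathcal L_l$ has exactly one family of four such edges, and all four cross $J_l$. Adjacent elements of $\mathcal L_l$ share two of these edges, and the cross-section is connected. Hence two sets $\mathcal L_l$ and $\mathcal L_{l'}$ are equal or disjoint.

For any $x$ spanned by these edges, their intersections with the plane at $x$ give a quadrilateral mesh $Q(x)$ of the cross-section. Its vertices are affine functions of $x$. At a point of one of the four edges, the other two partial derivatives of $\Phi$ project to almost the two sides of the quadrilateral there. So the angles of $Q(x)$ lie in $[c',\pi-c']$, where $c'>0$ depends only on $c$. The $8k$ corners of the holes are vertices of $Q(x)$, so $\mathcal L_l$ has at least $2k$ elements.

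We claim that the sets $\mathcal L_l$ are distinct. If not, $Q(x)$ is defined for $|x-l|\leq\frac13$, for some integer $l$ at which two holes are close. Undo the scaling by $\gamma$ in the cross-sections, and regard each edge of $Q(x)$ as a complex affine function $e(x)$. Let $\zeta_e$ be its complex zero (or $\infty$), and let $r_e=\min(\frac13,|\zeta_e-l|)$.

Suppose $e,e'$ are adjacent sides of a quadrilateral and $r_e\ll r_{e'}$. Between the points $l\pm\sqrt{r_er_{e'}}$, the argument of $e$ changes by almost $\pi$ and that of $e'$ hardly changes. This contradicts the angle bound. So $r_e$ and $r_{e'}$ are comparable, with a constant $C$ depending only on $c$. An edge on the outer boundary has a fixed direction and does not vanish, so it has $r_e=\frac13$. Hence $r_e\geq2r$ for every edge, where $r=\frac16C^{-4k^3}$. It follows that $|e(l+r)|\leq2|e(l)|$.

With the angle bound, this shows that the piecewise bilinear map from $Q(l)$ to $Q(l+r)$ is Lipschitz on each quadrilateral, with a constant $C'$ depending only on $c$. It carries the boundary of each hole to the boundary of the same hole. Two holes are joined by a segment of length $2s$ at $x=l$, and they are at least $r-s$ apart at $x=l+r$. Thus $r-s\leq2C's$, which is false for small $s$.

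So the $k^2-1$ sets $\mathcal L_l$ are disjoint. This gives $N\geq2k(k^2-1)\geq k^3$, a contradiction.
\end{proof}

\end{document}
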